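\documentclass[leqno]{amsart}
\usepackage{amssymb}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand\Irr{\operatorname{Irr}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\Aut{\operatorname{Aut}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\Br{\operatorname{Br}}
\newcommand\Rep{\operatorname{Rep}}
\newcommand\sgn{\operatorname{sgn}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}

\title{The Schur indices of the almost simple groups of Lie type}
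\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20C15; Secondary 20C33, 20G40}

\begin{abstract}
The Schur index of a character of a finite reductive group is part of a
cohomology class which also involves the automorphisms of the group. We show
that the Jordan decomposition preserves this class, up to an explicit cocycle,
in every characteristic. This describes the rational group algebras of the
almost simple groups of Lie type in terms of unipotent characters. For example,
the cuspidal unipotent characters of $E_7(16)$, which have Schur index~$1$,
give rise to characters of $\Aut(E_8(16))$ with Schur index~$4$. The proof uses
Soergel bimodules and motives over finite fields.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a connected reductive group over $k=\overline{\F}_p$, with connected
centre and simple adjoint quotient, and let $F$ be a Steinberg endomorphism
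of~$G$. For $G$ adjoint of type $E_7$, Geck \cite{Ge2} proved that the cuspidal
unipotent characters $E_7[\pm\xi]$, where $\xi=\sqrt{-q}$, have Schur index~$2$
if $q$ is a square, $p\equiv1\bmod4$ and $p$ is large. Ohmori \cite{Oh}
completed the determination of the local Schur indices of unipotent characters,
for all $p$, by means of crystalline cohomology.

Our aim is to pass from unipotent characters to all characters, and from $G^F$
to its extensions by automorphisms. For this, the Schur index has to be replaced
by a finer invariant. Let $S\subseteq G^F$ be the image of $G_{\rm sc}^F$, let
$Z=\Irr(G^F/S)$, let $\Gamma$ be a finite group of graph and field
automorphisms, and let $\cG=\Gal(\Qb/\Q)$. The group
\[\Sigma=Z\rtimes(\cG\times\Gamma)\]
acts semilinearly on $\Qb G^F$. So each $\chi\in\Irr(G^F)$, with stabilizer
$\Sigma_\chi$, has a class $[\chi]\in H^2(\Sigma_\chi,\Qb^\times)$. The Schur
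index of $\chi$ is the order of the restriction of $[\chi]$ to~$\cG_\chi$.

A Lusztig series $\cE(G^F,\theta)$ has an endoscopic group $(H,F')$, dual to
the centralizer of its semisimple parameter. The stabilizer $\Sigma_\theta$ of
the series acts on $\Qb H^{F'}$ through a homomorphism $\pi$. This homomorphism,
and the elementary cocycles $\kappa$ and $\beta_X$ below, are defined in
Section~\ref{sec2}.

\begin{thm}\label{thm1}
There is a Jordan decomposition $\chi\mapsto\psi$ from $\cE(G^F,\theta)$ onto the
set of unipotent characters of $H^{F'}$ which is equivariant for $\pi$ and
satisfies
\[[\chi]=\kappa+\pi^*[\psi]\qquad\text{in }H^2(\Sigma_\chi,\Qb^\times).\]
Consequently, for every group $X$ with $S\leq X\leq G^F\rtimes\Gamma$, there is
an equivalence
\[\Q X\text{\rm-mod}\;\simeq\;\prod_{\chi\in\Irr(G^F)/\Sigma_X}
\Rep\bigl(\Sigma_X\cap\Sigma_\chi,\ \beta_X-\kappa-\pi^*[\psi]\bigr).\]
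\end{thm}

Here $\Sigma_X$ is a subgroup of $\Sigma$ attached to $X$, and the factors are
module categories of crossed product algebras. The equivalence gives the
character fields and all local Schur indices of $X$. If $G$ is adjoint, $S$ is
simple and $\Gamma$ is as large as possible, then $G^F\rtimes\Gamma=\Aut(S)$.
So $X$ may be any almost simple group with socle~$S$.

The classes $[\psi]$ are evaluated in Section~\ref{sec3}, with one exception.
We do not evaluate them when $F$ or $\Gamma$ involves an exceptional isogeny of
$B_2$, $G_2$ or $F_4$; there the theorem is a reduction to unipotent characters.
Let $D$ be the rational quaternion algebra ramified at $p$ and $\infty$. For
$q=p^f$, the class of $E_7[\xi]$ is the pair
\[\bigl(D\otimes K,\ \xi^{-1}\bigr)\in\Br(K)\oplus K^\times/K^{\times f},
\qquad K=\Q(\xi).\]
The first entry is non-trivial exactly when $p$ splits in $K$, that is, when $q$
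is a square and $p\equiv1\bmod 4$. This is the theorem of Geck and Ohmori. By
Theorem~\ref{thm1}, the second entry also produces Schur indices, and these can
exceed~$2$.

\begin{thm}\label{thm2}
Assume that $G$ is adjoint and that $F$ is a Frobenius map. Let
$G^F\leq X\leq G^F\rtimes\Gamma$ and $n=[X:G^F]$, and let $m$ be the Schur index
of an irreducible character of $X$. Then $m^2$ divides $4n$, unless $G$ has type
$E_7$ or $E_8$, in which case $m^2$ divides $12n$.

Neither constant can be lowered: $\Aut(E_8(16))$, where $n=4$, has a character
with $m=4$, and $\Aut(E_7(8))$, where $n=3$, has one with $3\mid m$.
\end{thm}

As a bijection, the Jordan decomposition is known to commute with automorphisms
\cite{CS} and with the Galois action \cite{SV}. Turull \cite{Tu1} found the Schur
indices of the special linear groups. Farmar and Taylor \cite{FT} treat the
$p$-adic Brauer classes of regular and semisimple characters, and Dudas and Malle
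\cite{DM} the character fields of extended unipotent characters. The class
$[\chi]$ is a cohomological form of Turull's Brauer--Clifford class \cite{Tu2}.

We prove Theorem~\ref{thm1} by describing the two series of characters through
one category of Soergel bimodules. With $\ell$-adic coefficients, this idea is
due to Lusztig and Yun \cite{LY} and, in terms of categorical traces, to Eteve
\cite{Et}. We lift the description to motives and follow the action of $\Sigma$
through it. The difference $[\chi]-\kappa-\pi^*[\psi]$ is then carried by a
motive of dimension one. It therefore comes from the Brauer group of a number
field, and can be computed place by place, as in the work of Lusztig \cite{Lu2}
and Ohmori \cite{Oh}.

\section{Equivariant Brauer classes}\label{sec2}

Fix a pinning $(T,B,(x_\alpha))$ of $G$, with Weyl group $W$ and standard
Frobenius map $F_p$. Let $U$ be the unipotent radical of $B$. Call an
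automorphism $\gamma$ of the abstract group $G$ \emph{pinned} if some
$\gamma F_p^n$ is an isogeny which preserves $T$ and $B$ and sends each
$x_\alpha(t)$, $\alpha$ simple, to some $x_{\alpha'}(t^{p^a})$. Such a $\gamma$
is determined by its restriction to $T$. We may assume that $F$ is pinned.

Let $\tilde\Gamma$ be a group of pinned automorphisms in which $\langle F\rangle$
is central of finite index. Put $\Gamma=\tilde\Gamma/\langle F\rangle$ and
$\tilde\Sigma=Z\rtimes(\cG\times\tilde\Gamma)$. We write elements as
$h=z_h\sigma_h\gamma_h$, and $z\in Z$ acts on $\Qb G^F$ by $g\mapsto z(g)g$.
The pinned involution $\iota$ with $\iota(t)=w_0(t)^{-1}$ for $t\in T$ commutes
with all pinned automorphisms, so we may assume that $\iota\in\tilde\Gamma$.
For a number field $K$, put $\cG_K=\Gal(\Qb/K)$. Cohomology is continuous.

\begin{defn}
Let $V_\chi$ be a $\Qb G^F$-module affording $\chi\in\Irr(G^F)$. For
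$h\in\Sigma_\chi$ there is a $\sigma_h$-semilinear bijection $\rho_h$ of $V_\chi$,
unique up to a scalar, with $\rho_h(av)=h(a)\rho_h(v)$ for $a\in\Qb G^F$. Write
$\rho_h\rho_{h'}=c(h,h')\rho_{hh'}$. Then $[\chi]$ is the class of $c$.
\end{defn}

For an open subgroup $\Delta\leq\Sigma$ and $c\in H^2(\Delta,\Qb^\times)$, let
$\Rep(\Delta,c)$ be the category of finite-dimensional continuous semilinear
projective representations with a fixed cocycle in the class $c$. By Galois
descent, it is the module category of the crossed product $(E,\Delta/\cG_E,c)$,
for any large Galois number field $E$.

Let $S\leq X\leq G^F\rtimes\Gamma$. Let $\Gamma_X$ be the image of $X$ in
$\Gamma$, and put
\[Z_X=\Irr\bigl(G^F/(X\cap G^F)\bigr),\qquad
\Sigma_X=Z_X\rtimes(\cG\times\Gamma_X).\]
Regard $Z_X$ as a set of functions on
$\Omega=(G^F\rtimes\Gamma_X)/X=G^F/(X\cap G^F)$. The group of functions
$\Qb^\times Z_X$ is stable under $\cG\times\Gamma_X$. So
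$\hat\Sigma_X=\Qb^\times Z_X\rtimes(\cG\times\Gamma_X)$ is an extension of
$\Sigma_X$ by $\Qb^\times$. We denote its class by $\beta_X$; it is zero if
$\Gamma_X\subseteq X$.

\begin{lem}\label{morita}
We have $\Q X\text{\rm-mod}\simeq\prod_{\chi\in\Irr(G^F)/\Sigma_X}
\Rep(\Sigma_X\cap\Sigma_\chi,\beta_X-[\chi])$.
\end{lem}

\begin{proof}
By induction and Galois descent, a $\Q X$-module is the same as a $\Qb$-vector
bundle on $\Omega$ with a semilinear action of $\cG\times(G^F\rtimes\Gamma_X)$.
Since $Z_X$ is a basis of the functions on $\Omega$, this is the same as a
$\Qb G^F$-module $M$ with a compatible action of $\hat\Sigma_X$, in which
$\Qb^\times$ acts by scalars. By Clifford theory, sending $M$ to the family of
spaces $\Hom_{G^F}(V_\chi,M)$ is the required equivalence.
\end{proof}

Fix $N$ prime to $p$ and divisible by the orders of all finite tori of $G^F$.
The Lusztig series are indexed by the $F$-stable $W$-orbits of characters
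$\theta\colon T[N]\to\Qb^\times$. The group $\tilde\Sigma$ acts on these
characters, with $Z$ acting by translation. Let $\Phi_\theta$ be the set of
roots $\alpha$ with $\theta\circ\alpha^\vee=1$, and let $H$ be the pinned group
with torus $T$ and roots $\Phi_\theta$. As the centre of $G$ is connected, the
Weyl group $W_\theta$ of $H$ is the stabilizer of $\theta$.

If $h$ stabilizes $W\theta$, there is thus a unique $w_h\in W$ such that
$w_hh\theta=\theta$ and $w_h(\Phi^+_{h\theta})=\Phi_\theta^+$. By the isogeny
theorem, $w_h\gamma_h|_T$ extends to a pinned automorphism of $H$. We set
\[\pi(h)=\bar h=(\sigma_h,w_h\gamma_h),\qquad F'=w_FF.\]
By uniqueness of $w_h$, the map $\pi$ is a homomorphism.

Suppose that $\sigma_h$ raises $p$th roots of unity to the power
$\nu_h\in\F_p^\times$. By Lang's theorem there is $t_h\in T^F$, which we choose
to depend only on $\nu_h$, with $\alpha(t_h)=\nu_h$ for all simple $\alpha$. The
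element $t_h\,h(t_{h'})\,t_{hh'}^{-1}$ of $\Qb G^F$ is a scalar multiple of a
central element of $G^F$. Define $\kappa(h,h')^{-1}$ to be the scalar by which it
acts in the series $\cE(G^F,\theta)$. If $G$ is adjoint, then simply
\[\kappa(h,h')=z_h(t_{h'})=\pm1.\]
The next lemma adapts a familiar argument of Gow and Ohmori; compare
\cite[\S3]{FT}.

\begin{lem}\label{regular}
The regular character $\chi_0\in\cE(G^F,\theta)$ has class $[\chi_0]=\kappa$.
\end{lem}

\begin{proof}
For an $F$-orbit of simple roots, the corresponding coordinates of $u\in U^F$
range over a finite field and are conjugate over $\F_p$. Take the trace to
$\F_p$ of one of them, sum over the orbits, and apply a non-trivial character of
$\F_p$. This gives a $\Gamma$-invariant non-degenerate character of $U^F$. Its
eigenspace in $V_{\chi_0}$ is a line $\Qb v$; see \cite[\S8.1]{Ca}. The map
$t_h\rho_h$ preserves this line, so we may arrange that $t_h\rho_hv=v$. Now apply
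the identity $t_h\rho_h\,t_{h'}\rho_{h'}=c(h,h')\,t_hh(t_{h'})\rho_{hh'}$ to $v$.
\end{proof}

We shall use Chow motives over $k$ with coefficients in $\Qb$, and we allow a
formal change of parity of summands. The group $\cG$ acts through the
coefficients. Let $\Delta\leq\Sigma$ be open, with image $\cG_K$ in $\cG$. An
\emph{action with cocycle $c$} on a motive $M$ is a family of isomorphisms
$\varphi_h\colon\sigma_hM\to M$ with
$\varphi_h\circ\sigma_h(\varphi_{h'})=c(h,h')\varphi_{hh'}$, which on some open
subgroup comes from a model with coefficients in a number field. Dimensions and
determinants are taken in the alternating sense.

\begin{lem}\label{motive}
Let $\Delta$ act with cocycle $c$ on a motive $M$ of dimension $1$. Suppose that,
over a large finite field $\F_r$, the Frobenius of $M$ has determinant $r^{j/2}$
up to a root of unity. Then $c$ is inflated from a class $\eta\in\Br(K)$ which
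agrees with $j[D\otimes K]$ at every finite place.
\end{lem}

\begin{proof}
The determinant of an automorphism of $M$ is determined by the traces of its
powers. So it lies in $\Qb^\times$, is the same in all Weil cohomologies, and
commutes with $\cG$. Consider the extension of $\Delta$ formed by the pairs
$(h,a\varphi_h)$, $a\in\Qb^\times$. On the subgroup where $\sigma_h=1$, the
determinant is an equivariant homomorphism which is the identity on scalars.
Dividing by its kernel, we obtain an extension of $\cG_K$ by $\Qb^\times$. Its
class $\eta$ inflates to $c$.

Let $v$ be a place of $K$ above $\ell\neq p$. The determinant line of the
$\ell$-adic cohomology of $M$ is a one-dimensional semilinear representation of
the local extension. Hence $\eta_v=0$.

Let $v\mid p$, and let $E/K_v$ be a large finite Galois extension. The
determinant line of crystalline cohomology is an isocrystal of dimension
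$[E:\Q_p]$ and slope $j/2$, on which the crossed product $(E/K_v,\eta_v)$ acts.
By Dieudonn\'e--Manin, its endomorphism algebra is central simple over $\Q_p$, of
degree $[E:\Q_p]$ and invariant $j/2\bmod\Z$. Comparing dimensions, we see that
the crossed product is the centralizer of $K_v$. So $\eta_v$ has invariant
$[K_v:\Q_p]\,j/2$.
\end{proof}

\section{The classes of unipotent characters}\label{sec3}

In this section $G$ is adjoint and $F=F_p^f\tau$, where $\tau$ is a graph
automorphism of order $d$. Put $q=p^f$ and $n=fd$. Let $\rho$ be a cuspidal
unipotent character. The eigenvalues of $F^d$ on the $\rho$-isotypic parts of the
cohomology of the Deligne--Lusztig varieties $X_w$ lie in a single coset
$\lambda q^{d\Z}$, where $\lambda$ is a root of unity times $q^{d\epsilon/2}$ and
$\epsilon\in\{0,1\}$; see \cite[III.2]{DiM} and \cite[Ch.~11]{Lu1}. Here $g\in G^F$
acts by $(g^{-1})^*$. We attach the same $\lambda$ and $\epsilon$ to all
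characters in a Harish-Chandra series above $\rho$. We label $E_7[\pm\xi]$ so that
$\lambda=\pm\xi$.

Part (a) of the next result is known from \cite{Lu2} and \cite{Oh}. It comes out
of the same argument as part (b).

\begin{prop}\label{unip}
Let $\psi$ be a unipotent character, let $K=\Q(\psi)$, and let $A$ be the simple
component of $KG^F$ belonging to $\psi$.
\begin{itemize}
\item[(a)] The Brauer class of $A$ is $\epsilon[D\otimes K]$.
\item[(b)] There is $u\in A^\times$ with $u^n=\lambda$ and $u^{-1}gu=F_p(g)$ in
$A$ for all $g\in G^F$.
\end{itemize}
\end{prop}

\begin{proof}
Unipotent characters are fixed by $F_p$; see \cite[Theorem~2.5]{Ma}.

First let $\psi$ be cuspidal. By \cite[2.13, 2.15]{Lu2}, it has multiplicity
$\pm1$ in some $R_w=\sum_i(-1)^iH^i_c(X_w)$. Now $R_w$ is an integral combination
of the cohomologies of the smooth compactifications of \cite[\S9]{DL}, and these
are defined over $\F_p$. So there is a sum $M_0$ of their motives, with suitable
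parities, such that $M=\Hom_{G^F}(V_\psi,M_0)$ has dimension $1$. The group
$\cG_K$ acts on $M$ with class $-[\psi]$, and $\det(F^d\mid M)=\lambda p^{nj}$ for
some $j\in\Z$. Lemma~\ref{motive} gives (a) at the finite places. As $K$ is $\Q$
or totally imaginary \cite{Ge1}, the reciprocity law gives~(a).

By Skolem--Noether, there is $u_0\in A^\times$ with $u_0^{-1}gu_0=F_p(g)$, and
$b=u_0^n\in K^\times$. On the isotypic part $V_\psi\otimes M$ we have
$F_p^*=u_0\otimes\varphi$, where $\varphi$ commutes with the action of $\cG_K$.
Thus $y=\det\varphi\in K^\times$. Since $F_p^n=F^d$, we get $by^n=\lambda p^{nj}$.
Then $u=yp^{-j}u_0$ satisfies (b).

In general, $\psi$ occurs in $R_L^G(\rho)$, where $\rho$ is cuspidal. Either $L$
is a torus, or $L_{\rm ad}$ is simple and $\tau$ has order $d$ on it. The
intertwiners of $V_\rho$ for $\cG_K\times\langle F_p\rangle$ induce intertwiners of
$R_L^G(V_\rho)$ with the same cocycle. They fix the standard generators $T_s$ of
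the Hecke algebra, because $T_s$ is characterized by its double coset and by a
relation $(T_s-q_s)(T_s+1)=0$ with $q_s>1$. The simple module of this algebra
belonging to $\psi$ has a $K$-form; see \cite[\S9.3]{GP} and \cite[\S5]{Ge1}. So
$[\psi]$ and $[\rho]$ agree on $\cG_K\times\langle F_p\rangle$.
\end{proof}

\begin{rem}\label{explicit}
By Malle \cite[Theorems~2.4 and 2.5]{Ma}, a unipotent character extends to its
stabilizer in $G^F\rtimes\Gamma$; it is fixed by $\iota$, and by all of $\Gamma$
if it is not rational. So the stabilizer of $\psi$ in $\cG\times\Gamma$ is
$\cG_K\times\Gamma_\psi$. By Hilbert's Theorem~90,
\[H^2(\cG_K\times\Gamma_\psi,\Qb^\times)=\Br(K)\oplus H^2(\Gamma_\psi,K^\times).\]
The second component of $[\psi]$ is the cocycle of the units of $A$ which induce
$\Gamma_\psi$. If $\Gamma=\langle F_p\rangle$, Proposition~\ref{unip} says that
$[\psi]=(\epsilon[D\otimes K],\lambda^{-1})$.

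For split groups of type $A$, $D$ or $E_6$, extendibility shows that the second
component is $\lambda^{-1}$ plus a class of the group of graph automorphisms.
For an involution, this class is the $b\in K^\times/K^{\times2}$ such that the
extensions of $\psi$ have character field $K(\sqrt b)$. These fields are
determined in \cite{DM}. For triality the class is zero, since rational
extensions exist \cite{DM}.

Finally, a unipotent character of $H^{F'}$ is the pull-back of one of
$H_{\rm ad}^{F'}$, and this group is a direct product of groups of simple type.
Its intertwiners are tensor products of intertwiners of the factors, composed
with permutations of the factors. So its cocycle is the corresponding product of
the cocycles of the factors.
\end{rem}

\section{Soergel bimodules and Deligne--Lusztig motives}\label{sec4}

All constructions of this section and the next apply both to $(G,F,\theta)$ and to
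$(H,F',1)$. We use constructible motivic sheaves with coefficients in $\Qb$, their
six operations and their $\ell$-adic realization; see \cite{CD}, and \cite[\S2]{RS}
for stacks. Passing to perfections does not change these categories, so we may
treat pinned automorphisms as isomorphisms. Fix $\ell\neq p$ and an embedding
$\Qb\subseteq\Qb_\ell$.

Let $\tilde B\to B$ be the pull-back of the $N$th power map of $T$. Put
$P=[G/\tilde B]$ and $\cH=G\backslash P^2$. Direct image along the gerbe
$P\to G/B$ just takes $T[N]$-invariants. Sheaves on $\cH$ form a monoidal category
under convolution $*$. It splits into summands indexed by pairs
$(\theta',\theta'')$ of characters of $T[N]$, whose $\ell$-adic versions are the
monodromic Hecke categories of \cite[\S2]{LY}.

Let $\Delta_w$ and $\nabla_w$ be the $!$- and $*$-extensions of a rank one Kummer
motive on the orbit $w$, in degree $0$, and let $\delta=\Delta_1$; we omit the
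characters from the notation. Let $s=s_\alpha$ be a simple reflection. If the
character is trivial on $\alpha^\vee$, let $C_s$ be the rank one extension of this
Kummer motive to the closure of the orbit. Otherwise let $C_s=\Delta_s$. Let
$\cP=\bigoplus\cP_{\theta',\theta''}$ be the category generated by the objects
$\delta$ and $C_s$ under convolution, direct sums, summands and the twists
$(n)[2n]$. It is graded by $\Hom^\bullet(M,M')=\bigoplus_n\Hom(M,M'(n)[2n])$.

Define $\Psi=r_*a^*$, where $a\colon G^F\backslash P\to\cH$ is the smooth map
$x\mapsto(x,Fx)$ and $r\colon G^F\backslash P\to BG^F$ is proper. For $\Delta_w$ in
the summand $(\theta,F\theta)$, the realization of $\Psi(\Delta_w)$ is the
cohomology with compact support which defines the Deligne--Lusztig character
$R_w(\theta)$. Let $R$ be the symmetric algebra of $X^*(T)\otimes\Qb$.

\begin{lem}\label{form}
For $M,M'\in\cP$, realization induces an isomorphism
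\[\Hom^\bullet(M,M')\otimes_{\Qb}\Qb_\ell\cong\textstyle\bigoplus_i
\Hom(M_\ell,M'_\ell[i]).\]
Moreover, $\Psi(M)$ is a Chow motive with an action of $G^F$.
\end{lem}

\begin{proof}
A non-trivial Kummer motive on $\mathbb G_m$ is clean and has no cohomology. So, if
the character is non-trivial on $\alpha^\vee$, then $\Delta_s=\nabla_s$ and
$\Delta_s*\Delta_s\cong\delta(-1)[-2]$. In the other case, $\Delta_w*C_s$ is an
extension of twists of $\Delta_w$ and $\Delta_{ws}$, and likewise for $\nabla$.
These are the rank one computations of \cite[\S3]{LY}. Hence a product of objects
$C_s$ is an iterated extension of objects $\Delta_w(n)[2n]$, and also of objects
$\nabla_w(n)[2n]$.

Now $\Hom(\Delta_w,\nabla_v(n)[i])$ vanishes for $v\neq w$. For $v=w$ it is the
motivic cohomology of $BT$. As the higher $K$-groups of $k$ are torsion, this is
$R$, placed in the bidegrees $i=2n$. The first assertion follows by d\'evissage.

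Each $C_s$ has weight $0$ in the sense of \cite{Bo}. Weight $0$ is preserved by
external products, smooth pull-back and proper direct image, and the objects of
weight $0$ over $k$ are the Chow motives.
\end{proof}

Let $\cS$ be the graded category of Soergel $R$-bimodules for $W_\theta$. It is
generated by the $B_s=R\otimes_{R^s}R$, with $1\otimes1$ in degree $0$, and its
objects have duals. We need two results of Lusztig and Yun \cite[\S\S4--8]{LY}.
\begin{itemize}
\item[(S1)] The indecomposable object $\Theta\in\cP_{\theta,\theta}$ of largest
support, suitably twisted, is a coalgebra. The functor $\Hom^\bullet(\Theta,-)$ is
a monoidal equivalence $\cP_{\theta,\theta}\simeq\cS$. The object corresponding to
$B_s$ has class $[\Delta_s]+[\delta]$ in the $\ell$-adic Grothendieck group.
\item[(S2)] For $\theta',\theta''\in W\theta$, let $w$ be the element with
$w\theta''=\theta'$ and $w(\Phi^+_{\theta''})=\Phi^+_{\theta'}$. Then $\Delta_w$ is
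an invertible object of $\cP_{\theta',\theta''}$, and conjugation by it acts on $R$
through $w$. Its twists are called \emph{minimal}. A product of minimal objects is
minimal.
\end{itemize}
These results are proved there over $\Qb_\ell$, and they descend to $\cP$ by
Lemma~\ref{form}. Indeed, indecomposable objects and their isomorphism classes are
unaffected by an extension of algebraically closed fields, and the comultiplication
of $\Theta$ is determined by the counit through linear equations. We identify
$\cP_{\theta,\theta}$ with $\cS$.

\begin{lem}\label{rigid}
Let $J$ be a linear graded monoidal autoequivalence of $\cS$ which is the identity
on $R=\Hom^\bullet(R,R)$. Then there is a unique monoidal isomorphism
$J\cong\mathrm{id}$. The same holds over $\Qb_\ell$.
\end{lem}

\begin{proof}
The bimodule $\Theta=R\otimes_{R^{W_\theta}}R$ represents the forgetful functor. Up
to shift, it is the only indecomposable object such that the sums of its shifts
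form a tensor ideal. As $\Hom^\bullet(\Theta,R)=R$, there is a unique isomorphism
$J\Theta\cong\Theta$ respecting the counits. It respects the comultiplications,
because $\Theta\otimes_R\Theta$ is one-dimensional in degree $0$. So the maps
$Y=\Hom^\bullet(\Theta,Y)\to\Hom^\bullet(J\Theta,JY)=JY$ form a monoidal
isomorphism.

A monoidal automorphism of the identity functor acts on $B_s$ by a scalar. This
scalar is $1$, by naturality for the multiplication map $B_s\to R$. This proves
uniqueness.
\end{proof}

Write $FE$ for $F_*E$. The map $(x,y)\mapsto(y,Fx)$ of $G^F\backslash P^2$ gives
natural isomorphisms
\[t_{E,M}\colon\Psi(M*FE)\longrightarrow\Psi(E*M),\]
which are multiplicative in $E$. If $E$ has a dual, then a morphism
$\beta\colon E*M\to M'*FE$ defines a map
\[[E,\beta]\colon\Psi(M)\to\Psi(E^\vee*M'*FE)\xrightarrow{\ t\ }
\Psi(E*E^\vee*M')\to\Psi(M').\]
It depends only on the isomorphism class of the pair $(E,\beta)$. By naturality and
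multiplicativity of $t$, we have
\begin{equation}\label{paste}
[E',\beta']\circ[E,\beta]=[E'*E,\ (\beta'*1)\circ(1*\beta)].
\end{equation}

The group $\tilde\Sigma$ acts on $\cP$, compatibly with convolution, $\Psi$ and $t$.
For $\cG\times\tilde\Gamma$ this is transport of structure. An element $z\in Z$
corresponds to an $F$-stable multiplicative rank one sheaf on $G$, cut out of a
central covering \cite[Lemma~2.3]{LY}, and it acts by tensoring with this sheaf.
The pull-back of this sheaf under the Lang map is constant, with $G^F$ acting by
the corresponding linear character. The required compatibilities are equalities
between isomorphisms of rank one sheaves on powers of $G$, and they hold because
they hold at the identity element.

For $h\in\tilde\Sigma$ stabilizing $W\theta$, choose a minimal object
$\mu_h\in\cP_{\theta,h\theta}$. Let $\bar h=\pi(h)$ act on $\cS$ through its action
on $R$. By (S2) and Lemma~\ref{rigid}, there is a unique family of isomorphisms
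\[b_h\colon\mu_h*hY\longrightarrow\bar hY*\mu_h\qquad(Y\in\cS)\]
which is natural and multiplicative in $Y$. The uniqueness also shows that
\begin{equation}\label{coh}
\text{every isomorphism $\mu_h*h\mu_{h'}\cong\mu_{hh'}$ carries
$b_h\circ h(b_{h'})$ to $b_{hh'}$.}
\end{equation}
Here and below, isomorphisms between indecomposable objects are homogeneous, but
may have any degree.

\begin{defn}
Let $\cT$ be the twisted horizontal trace of $\cS$; compare \cite{BPW}. It has the
same objects as $\cS$, its graded spaces of morphisms are the coends
\[\cT(Y,Y')=\int^{E\in\cS}\Hom^\bullet(E*Y,\ Y'*F'E),\]
and composition is given by the rule \eqref{paste}. The identity of $E*Y*F'E$
defines a morphism $t_{E,Y}\colon Y*F'E\to E*Y$ of $\cT$. The formula
$\Psi_G(Y)=\Psi(Y*\mu_F)$, together with $b_F$ and the maps $[E,\beta]$, defines a
functor $\Psi_G$ on $\cT$. The triple $(H,F',1)$ gives a second functor $\Psi_H$ on
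the same category $\cT$.
\end{defn}

The following is a version for pure complexes of the computation of the trace of
Frobenius in \cite{Et}. We give a direct proof.

\begin{prop}\label{trace}
For $Y,Y'\in\cS$, the functor $\Psi_G$ induces an isomorphism
\[\cT(Y,Y')\otimes\Qb_\ell\cong\Hom_{G^F}\bigl(H^*\Psi_G(Y),H^*\Psi_G(Y')\bigr).\]
\end{prop}

\begin{proof}
By Lemma~\ref{form}, we may work with $\ell$-adic sheaves. Consider the diagram
\[\begin{array}{ccccc}
\cH\times\cH&\leftarrow&G\backslash P^3&\rightarrow&\cH\\
\uparrow&&\uparrow&&\uparrow\\
G\backslash P^3&\leftarrow&G^F\backslash P^2&\rightarrow&G^F\backslash P\\
\downarrow&&\downarrow&&\downarrow\\
\cH&\leftarrow&G^F\backslash P&\rightarrow&BG^F.
\end{array}\]
A point $(x,y)$ in the centre goes up to $(x,y,Fx)$, left to $(y,Fx,Fy)$, right to
$x$ and down to $y$. The top row defines the functor $c(E\boxtimes M)=E*M$, and the
left column defines $c'(E\boxtimes M)=M*FE$. The other two sides define $\Psi$. The
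arrows pointing up or left are smooth, the others are proper, and all four squares
are cartesian by Lang's theorem. The resulting isomorphism $\Psi c'\cong\Psi c$
is~$t$.

Passing to right adjoints along the rows, we obtain a morphism
$c'c^R\to\Psi^R\Psi$. It is an isomorphism, because this holds square by square.
At the top left we use smooth base change, and at the top right the commutation of
$!$-pull-back with smooth pull-back. At the bottom left we use composition of direct
images, and at the bottom right base change for $!$-pull-back. Put $M=Y*\mu_F$,
$M'=Y'*\mu_F$ and $K=c^RM'$. We get
\begin{equation}\label{adj}
\Hom^\bullet(M,c'K)\cong\Hom^\bullet(\Psi M,\Psi M'),
\end{equation}
where $f$ is sent to $\Psi(\mathrm{counit})\circ t\circ\Psi(f)$.

Next we use weights over a large finite field; see \cite[\S5]{BBD} and \cite{Su}.
The complexes $M$, $M'$ are pure of weight $0$, and $K$ has weights $\geq0$. Any
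complex $L$ of weights $\geq0$ lies in a triangle $Q\to L\to L'$, with $Q$ pure of
weight $0$ and $L'$ of weights $\geq1$. Indeed, this is clear for shifted simple
perverse sheaves, and it passes to extensions because $\Hom(Q,L'[1])=0$ over the
finite field \cite[5.1.15]{BBD}. Choose such triangles
\[Q_0\to K\to K_1,\qquad Q_1\to K_1[-1]\to K_2.\]

Let $\phi$ be $\Hom^\bullet(M,c'(-))$, or $\Hom^\bullet(Q,-)$ with $Q$ pure of weight
$0$. Then $\phi$ preserves lower bounds on weights. By Lemma~\ref{form} and the
K\"unneth formula, $\phi(Q_0)$ and $\phi(Q_1)$ are pure of weight $0$. So is
$\phi(K)$: in the first case by \eqref{adj}, and in the second because it equals
$\Hom^\bullet(cQ,M')$. Taking parts of weight $0$, we find that
\[\phi(Q_1)\to\phi(Q_0)\to\phi(K)\to0\]
is exact. Now consider the natural map
\[\int^{Q\ \rm pure}\Hom^\bullet(Q,L)\otimes\Hom^\bullet(M,c'Q)\longrightarrow
\Hom^\bullet(M,c'L).\]
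It is bijective for $L=Q_0,Q_1$ by Yoneda's lemma, and hence for $L=K$.

Over $k$, a pure complex $Q$ is a sum of shifts of external products of objects of
$\cP$. Only the products $E\boxtimes(E'*\mu_F)$ with $E,E'\in\cS$ contribute. So, by
\eqref{adj}, the rule $g\otimes f\mapsto\Psi_G(g\circ t_{E,E'}\circ f)$ is a bijection
\[\int^{E,E'}\Hom^\bullet(E*E',Y')\otimes\Hom^\bullet(Y,E'*F'E)\longrightarrow
\Hom^\bullet(\Psi M,\Psi M').\]
It factors through $\cT(Y,Y')\otimes\Qb_\ell$. The map to that space is onto, as one
sees by taking $E'=E^\vee*Y'$. The proposition follows.
\end{proof}

Adjoin to $\cT$ the images of idempotents of degree $0$. By
Proposition~\ref{trace}, an indecomposable object $x$ has only scalar endomorphisms,
and $H^*\Psi_G(x)$ is an irreducible module placed in a single degree $i_x$. Let
$\chi_x$ be its character. The characters occurring in the cohomology of the
$\Psi(\Delta_w)$ are those of $\cE(G^F,\theta)$; see \cite[6.2, 7.7]{DL}. So
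$x\mapsto\chi_x$ is a bijection from the isomorphism classes of indecomposable objects
onto this series. In the same way, $\Psi_H$ gives a bijection $x\mapsto\psi_x$ onto the
unipotent characters of $H^{F'}$, and degrees $i'_x$.

\section{Automorphisms, Frobenius eigenvalues and duality}\label{sec5}

Each $\bar h$ commutes with $F'$, and so acts on $\cT$.

\begin{prop}\label{equiv}
For $h\in\tilde\Sigma$ stabilizing $W\theta$, there are isomorphisms
$u_h\colon h\Psi_G(x)\to\Psi_G(\bar hx)$, natural in $x\in\cT$, with the following
properties.
\begin{itemize}
\item[(a)] $u_h\circ h(u_{h'})$ is a multiple of $u_{hh'}$, by a scalar independent
of $x$.
\item[(b)] On $Y\in\cS$, the map $u_F$ is inverse to $\Psi_G(t_{Y,R})$.
\end{itemize}
\end{prop}

\begin{proof}
Since $hF=Fh$, there is by (S2) an isomorphism
$j_h\colon\mu_h*h\mu_F\to\mu_F*F\mu_h$, unique up to a scalar. We take
$j_F=\mathrm{id}$. For $Y\in\cS$, form the composite
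\[\beta_h\colon\mu_h*h(Y*\mu_F)\xrightarrow{\ b_h\ }\bar hY*\mu_h*h\mu_F
\xrightarrow{\ j_h\ }(\bar hY*\mu_F)*F\mu_h.\]
Let $u_h$ be the isomorphism $h\Psi\cong\Psi h$ followed by $[\mu_h,\beta_h]$.

Take a morphism of $\cT$ represented by $(E,\beta)$. By \eqref{paste}, the two ways
round its naturality square are given by pairs with first entries $\mu_h*hE$ and
$\bar hE*\mu_h$. The map $b_h$ is an isomorphism between these pairs. Indeed, $b_h$ is
natural and multiplicative, and $j_h$ carries $b_h\circ h(b_F)$ to $b_F\circ F(b_h)$
by \eqref{coh}. Thus $u_h$ is natural on $\cT$.

By \eqref{paste}, the map $u_h\circ h(u_{h'})$ is given by a pair with first entry
$\mu_h*h\mu_{h'}$. By \eqref{coh}, this pair is isomorphic to
$(\mu_{hh'},j\circ b_{hh'})$, where $j$ is built from $j_h$ and $j_{h'}$ and does not
involve $Y$. As $j$ is a multiple of $j_{hh'}$, we get (a).

Finally, let $M=Y*\mu_F$. Since $F$ is the identity on $G^F$, we have
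$F\Psi(M)=\Psi(M)$. By the definition of $t$, the isomorphism $\Psi(M)\to\Psi(FM)$ is
inverse to $[M,\mathrm{id}]$. By \eqref{paste}, we have
$\Psi_G(t_{Y,R})\circ[\mu_F,\beta_F]=[M,\mathrm{id}]$. This is (b).
\end{proof}

\begin{cor}\label{frob}
Over a large finite field $\F_r$, the quotient of the Frobenius eigenvalues on
$H^*\Psi_G(x)$ and $H^*\Psi_H(x)$ is the same for all indecomposable $x$. In
particular, $i_x-i'_x$ is constant.
\end{cor}

\begin{proof}
Choose $n$ such that $F^n$ is the standard Frobenius map over $\F_r$ and fixes
$\theta$, and such that $\mu_F$, the objects $B_s$ and the maps $B_s\to\delta$ have
models over $\F_r$. Let $Y$ be a product of objects $B_s$. Its model gives an
isomorphism $\omega_Y\colon F'^nY\to Y$, which is the product of the $\omega_{B_s}$.
Now $\omega_{B_s}$ is the only isomorphism of degree $0$ compatible with $B_s\to R$.
So $\omega_Y$ is the same for $G$ and for $H$.

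For $M=Y*\mu_F$, the inverse Frobenius of $\Psi(M)$ is the map
$\Psi(M)\to\Psi(F^nM)$, followed by the isomorphism given by the model of $M$. This is
$\Psi_G(\omega_Y)\circ u_{F^n}$, up to a scalar coming from $\mu_F$. By
Proposition~\ref{equiv}, the Frobenius is therefore $c_G\Psi_G(f_Y)$, where the scalar
$c_G$ does not depend on $Y$ and $f_Y\in\cT(Y,Y)$ is the same for $G$ and for $H$.

Up to twist, there are finitely many $x$, and each is a summand of some $Y$. Enlarge
$r$ so that the corresponding idempotents are defined over $\F_r$. The quotient in
question is then $c_G/c_H$. Its absolute value is $r^{(i_x-i'_x)/2}$.
\end{proof}

Suppose that $\chi\circ\iota=\bar\chi$. Then $V_\chi$ has a non-degenerate bilinear
form with $(gv,\iota(g)v')=(v,v')$. Let $\sgn(\chi)=\pm1$ be its symmetry sign. Let
$\sigma\in\cG$ be a complex conjugation. Comparing the form with an invariant positive
hermitian form, we see that $\sgn(\chi)$ is the sign of the real scalar
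$\rho_{\sigma\iota}^2$. So it is the restriction of $[\chi]$ to
$H^2(\langle\sigma\iota\rangle,\Qb^\times)=\{\pm1\}$. Note that
$\sigma\iota\,\theta=w_0\theta$, and hence $\pi(\sigma\iota)=\sigma\iota_H$, where
$\iota_H$ is the involution of $H$ defined like $\iota$.

\begin{cor}\label{dual}
The product $\sgn(\chi_x)\sgn(\psi_x)$ is the same for all $x$ with
$\psi_x\circ\iota_H=\bar\psi_x$.
\end{cor}

\begin{proof}
We work over $\Qb_\ell$. Let $\dagger$ be the composite of $\iota$ with Verdier duality
on $\cH$, normalized as in \cite[\S2]{LY} so that the unit is self-dual. Duality
commutes with proper direct image and, with this normalization, with the smooth
pull-backs which define $*$ and $\Psi$. So $\dagger$ is a contravariant monoidal
involution which commutes with $F$. The functor $\Psi$ carries it to the
$\iota$-twisted dual of $G^F$-modules, compatibly with biduality. The dual of $t$ is
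$t^{-1}$, since $t$ comes from an isomorphism of stacks.

Choose a minimal object $\mu\in\cP_{\theta,w_0\theta}$. Then
$Y\mapsto\mu*\dagger Y*\mu^{-1}$ is a contravariant monoidal autoequivalence of $\cS$
which acts on $R$ as $\iota_H$. By Lemma~\ref{rigid}, it is uniquely isomorphic to the
functor $\dagger_H$ attached to $(H,F',1)$. By uniqueness again, \eqref{coh} holds for
the relations $\dagger F=F\dagger$ and $\dagger^2=1$. By Proposition~\ref{trace} for
$H$, the functor $\dagger_H$ extends to $\cT$, and it sends $t$ to $t^{-1}$.

The construction in Proposition~\ref{equiv} now gives an isomorphism
$u\colon\dagger\Psi_G\cong\Psi_G\dagger_H$, natural on $\cS$. The remaining checks in
that proof can be made on isomorphisms, where $\dagger$ followed by inversion is
covariant. They show that $u$ commutes with the maps $t$, so that it is natural on
$\cT$, and that $u$ respects biduality up to a scalar $s$ independent of $x$.

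An isomorphism $x\cong\dagger_Hx$ therefore gives forms on $H^*\Psi_G(x)$ and
$H^*\Psi_H(x)$ whose graded symmetry signs differ by $s$. That is,
$(-1)^{i_x}\sgn(\chi_x)=s\,(-1)^{i'_x}\sgn(\psi_x)$. Now use Corollary~\ref{frob}.
\end{proof}

\section{Proofs of Theorems~\ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem~\ref{thm1}]
We use the bijection $\chi_x\mapsto\psi_x$. It is equivariant by
Proposition~\ref{equiv}. The multiplicity of $\chi_x$ in the alternating sum of the
cohomology of $\Psi_G(Y)$ is $(-1)^{i_x}\dim\cT(x,Y)$, and similarly for $H$. The
classes of the objects $Y$ span $\Z W_\theta$. So (S1) and Corollary~\ref{frob} give
\[\langle\chi_x,R_{ww_F}(\theta)\rangle=\pm\langle\psi_x,R_w^H(1)\rangle
\qquad(w\in W_\theta),\]
with a sign independent of $x$ and $w$. Thus the bijection is a Jordan decomposition.
Let $\psi_0=\psi_{x_0}$ be the Steinberg character. Then $\chi_0=\chi_{x_0}$ is the
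regular character, because the latter is uniform with these multiplicities
\cite[\S8.4]{Ca}. We have $[\chi_0]=\kappa$ by Lemma~\ref{regular}. Also $[\psi_0]=0$,
as $\psi_0$ occurs once in the permutation module on Borel subgroups.

Fix $x$, and write $\chi=\chi_x$ and $\psi=\psi_x$. Consider the motive
\[M_0=\Psi_G(x)\otimes\Psi_H(x)^\vee\otimes\Psi_G(x_0)^\vee\otimes\Psi_H(x_0).\]
For $h\in\tilde\Sigma_\chi$, choose isomorphisms $\bar hx\cong x$ and
$\bar hx_0\cong x_0$. Together with the maps $u_h$ for $G$ and for $H$, they give an
isomorphism $hM_0\cong M_0$. Each of these four ingredients is used once directly and
once dually, so all scalars and twists cancel. By Proposition~\ref{equiv}(a), we
obtain an action of $\tilde\Sigma_\chi$ with trivial cocycle. By part (b), $F$ acts as
the identity. The finitely many objects involved have coefficients in a number field,
so we have a continuous action of $\Sigma_\chi$. Now put
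\[M=\Hom_{(G^F\times H^{F'})^2}\bigl(V_\chi\otimes V_\psi^*\otimes V_{\chi_0}^*
\otimes V_{\psi_0},\ M_0\bigr).\]
Then $\Sigma_\chi$ acts on $M$ with class $\kappa+\pi^*[\psi]-[\chi]$. By
Corollary~\ref{frob}, $M$ has dimension $1$ and its Frobenius has determinant $1$. So,
by Lemma~\ref{motive}, this class is inflated from some $\eta\in\Br(K)$ which vanishes
at all finite places. Here $\cG_K$ is the image of $\Sigma_\chi$ in $\cG$.

Let $v$ be a real place of $K$, with complex conjugation $\sigma$. Then some pinned
automorphism of $H$ sends $\psi$ to $\bar\psi$. Only factors of exceptional or Suzuki
type have non-real unipotent characters. Since $G_{\rm ad}$ is simple, $H_{\rm ad}$ has
at most one such factor, and automorphisms fix its non-real unipotent characters
(Remark~\ref{explicit}). Hence $\psi$ is real. It is also fixed by $\iota_H$, so the
involution $\sigma\iota$ lies in $\Sigma_\chi$. Restricting to it, we find that
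\[\eta_v=\sgn(\chi)\sgn(\psi)\sgn(\chi_0)\sgn(\psi_0),\]
which is trivial by Corollary~\ref{dual}. By the Albert--Brauer--Hasse--Noether
theorem, $\eta=0$. This proves the formula for $[\chi]$. The second assertion follows
from Lemma~\ref{morita}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm2}]
Let $\tilde\chi\in\Irr(X)$ have character field $K$ and Brauer class $b$, of order $m$.
The group $\Gamma_X$ has a normal series with cyclic factors. Going up this series, we
choose a constituent and pass to the Clifford correspondent at each step. We arrive at
a subgroup $\Lambda\leq\Gamma_X$ and a character $\chi_1$ of $G^F\Lambda$ which induces
$\tilde\chi$ and extends some $\chi\in\Irr(G^F)$. By Clifford's theorem, all choices
lead to conjugate pairs $(\Lambda,\chi_1)$. So the stabilizer $\Delta$ of the pair in
$\cG_K\times\Gamma_X$ maps onto $\cG_K$, with kernel $\Lambda$. The intertwiners of
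$V_\chi$ induce semilinear intertwiners of the induced module. Hence $b$ inflates to
$[\chi]|_\Delta$.

Put $d=n/|\Lambda|$. Let $e$ be the order of $[\chi]|_\Delta$, and let $e_0$ be the
Schur index of $\chi$. The kernel of inflation is a quotient of
$\Hom(\Lambda,\Qb^\times)^\Delta$, so it is killed by $|\Lambda|$. The index of
$\Delta\cap\cG$ in $\cG_K$ divides $d$, and $e_0b$ vanishes on this subgroup. Therefore
\[m\mid e\,|\Lambda|\qquad\text{and}\qquad m\mid e_0\,d.\]
Since $\kappa$ vanishes on $\cG\times\Gamma$, we have $[\chi]=\pi^*[\psi]$ there. If
$\psi$ is real, then $[\psi]=[\bar\psi]=-[\psi]$. So $e$ and $e_0$ divide $2$, and
$m^2\mid4n$. If $\psi$ is not real, we apply Section~\ref{sec3} in three cases.

(1) Suppose that $\Phi_\theta$ contains all roots. Then $\chi$ is a unipotent character
times a linear one, and it extends to its stabilizer. In type $E_6$ we have $d\leq2$ and
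$e_0=1$. In the other types $d=1$ and $e_0\leq2$. So $m\leq2$.

Otherwise $G$ has type $E_7$ or $E_8$, and the non-real factor of $\psi$ belongs to a
factor of $H$ of type $E_6$ or $E_7$. Its eigenvalue satisfies $\lambda^6=1$ or
$\lambda=\pm\xi$.

(2) Suppose that $\lambda^6=1$. Then $e\mid6$. The group $\pi(\cG_\chi)$ induces only
graph automorphisms of this factor, so $e_0\mid2$. Thus $m^2\mid12n$.

(3) Suppose that $\lambda=\pm\xi$. Then $e\mid4$, because $\xi^4=(p^2)^f$. The group
$H_{\rm ad}$ has type $E_7$ or $E_7\times A_1$, so it has no graph automorphisms. Hence
$b-[D\otimes K]$ vanishes on $\Delta\cap\cG$. So $m$ divides both $4|\Lambda|$ and
$\operatorname{lcm}(2,d)$, which implies $m^2\mid4n$.

It remains to give the two examples. Let $p=2$ and
$X=G^F\rtimes\langle F_2\rangle$, and take the following data.
\[\begin{array}{c|c|c|c|c|c}
G^F&f&\text{type of }H&\text{order $r$ of }\theta&\lambda&K=\Q(\psi)\\\hline
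E_8(16)&4&E_7&15&4i&\Q(i)\\
E_7(8)&3&E_6&7&\zeta_3&\Q(\zeta_3)
\end{array}\]
Here $\psi$ is the cuspidal unipotent character with eigenvalue $\lambda$. We obtain
$\theta$ by composing a primitive character of $T$, orthogonal to the indicated
subsystem, with a character of order $r$. Its pairings with the other coroots are
$\pm1$ or $\pm2$, so $\Phi_\theta$ is as stated. The only powers of $\theta$ in
$W\theta$ are $\theta^{\pm1}$.

In both cases $(\Z/r)^\times/\{\pm1\}$ is cyclic of order $f$, generated by $2$. So
$\Sigma_X\cap\Sigma_\chi$ is the graph of a surjection
$\cG_K\to\Gal(L/K)\cong\Gamma_X$, where $L=K(\zeta_r+\zeta_r^{-1})$. Thus $\chi$ induces
an irreducible character of $X$ with character field $K$ and Brauer class
$\pi^*[\psi]$. By Remark~\ref{explicit}, this is the class of a cyclic algebra
$(L/K,\lambda^{-1})$, plus a class of order at most $2$.

Take a prime of $K$ above $5$ in the first case, and above $7$ in the second. The
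extension $L/K$ is totally and tamely ramified there, of degree $f$. So the local index
of the cyclic algebra is the order of $\lambda$ in the multiplicative group of the
residue field, modulo $f$th powers. The residue of $4i$ generates $\F_5^\times$, and the
residue of $\zeta_3$ is not a cube in $\F_7$. Hence $m=4$ in the first case and $3\mid m$
in the second.
\end{proof}

\end{document}
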